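\documentclass[12pt]{amsart}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[noadjust]{cite}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\HFK}{\widehat{HFK}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\init}{in}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Positive Knots are Ribbon Concordance Minimal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that positive knots, and hence special alternating knots, are minimal with respect to ribbon concordance. This confirms two conjectures of Boninger and Greene. More generally, if the top knot Floer group of a knot is supported in Maslov gradings of one parity, then every other knot below it has smaller genus. It follows that no infinite descending chain of ribbon concordances begins at an alternating knot.
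\end{abstract}

\maketitle

\section{Introduction}

A knot $K \subset S^3$ is {\em positive} if it has an oriented diagram without negative crossings. Up to mirroring, this class contains the torus knots and the {\em special alternating} knots, those having an alternating diagram with an orientable chessboard surface.

Let $C \subset S^3 \times I$ be a smooth concordance between knots $K_0 \subset S^3 \times \{0\}$ and $K_1 \subset S^3 \times \{1\}$. Following Gordon \cite{gor81}, we call $C$ a {\em ribbon concordance from $K_1$ to $K_0$} if projection to $I$ restricts to a Morse function on $C$ without local maxima, and we then write $K_0 \leq K_1$. This relation is a partial order by a theorem of Agol \cite{ago22}. The knot $K_1$ is {\em ribbon concordance minimal} if $K_0 \leq K_1$ forces $K_0$ to be isotopic to $K_1$, which we write as $K_0 \simeq K_1$.

Joining the components of a split link $J_0 \sqcup J_1$ along a band $b$ produces a {\em band sum} $J_0 \#_b J_1$. It is {\em trivial} if some splitting sphere meets $b$ in a single arc, and a knot is {\em band prime} if all of its descriptions as a band sum are trivial. Miyazaki proved that $J_0 \# J_1 \leq J_0 \#_b J_1$, and that these two knots are isotopic only if the band sum is trivial \cite{miy98,miy20}. Thus minimal knots are band prime.

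We prove:

\begin{thm}
\label{thm:positive}
Positive knots are ribbon concordance minimal. In particular, so are special alternating knots.
\end{thm}

Boninger and Greene showed that special alternating knots are band prime, and they conjectured both statements of Theorem \ref{thm:positive} \cite[Theorem 1.1, Conjectures 1.3 and 1.6]{bogr24}. Tagami independently asked whether positive knots are minimal \cite{tag23}. Minimality was known for torus knots \cite{gor81}, for fibered positive knots \cite{bamo17,bogr24}, and for positive two-bridge knots \cite{tag23}. The closest earlier result is due to Boninger, who proved that positive knots are band prime, and that they are minimal when the leading coefficient of the Alexander polynomial is a prime power \cite[Theorems 1.2 and 1.3]{bon25}.

Positivity enters our argument only through two of its consequences. The first is Rudolph's theorem that the Seifert genus $g$ of a positive knot equals its smooth $4$-genus $g_4$ \cite{rud93,rud99}. The second concerns knot Floer homology, which we take with $\mathbb{F}_2$ coefficients. Call $K$ {\em coherent} if $\HFK(K,g(K))$ is supported in Maslov gradings of a single parity. Equivalently, its dimension is the absolute value of the coefficient of $t^{g(K)}$ in the symmetrized Alexander polynomial $\Delta_K$. Cheng, Hedden, and Sarkar proved that pseudo-alternating knots are coherent \cite[Corollary 1.6]{chs22}. This class includes the homogeneous knots, and hence all positive and all alternating knots \cite{cro89}. Fibered knots are coherent as well. Our main theorem applies to all of these:

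\begin{thm}
\label{thm:main}
Suppose that $K_1$ is coherent and $K_0 \leq K_1$. Then either $g(K_0) < g(K_1)$ or $K_0 \simeq K_1$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
If $K_1$ is positive and $K_0 \leq K_1$, then $g(K_0) \geq g_4(K_0) = g_4(K_1) = g(K_1)$. Since $K_1$ is coherent, $K_0 \simeq K_1$. Minimality is preserved by mirroring, which gives the second statement.
\end{proof}

In the same way, every coherent knot with $g = g_4$ is minimal. Without that assumption we still obtain a strict form of Gabai's inequality for the genus of a band sum \cite{gab87}:

\begin{cor}
\label{cor:band}
If a non-trivial band sum $J_0 \#_b J_1$ is coherent, then $g(J_0 \#_b J_1) > g(J_0) + g(J_1)$.
\end{cor}

\begin{proof}
By Miyazaki's results, Theorem \ref{thm:main} applies to the distinct knots $J_0 \# J_1 \leq J_0 \#_b J_1$.
\end{proof}

Gordon asked whether every descending sequence of ribbon concordances stabilizes \cite[Question 6.2]{gor81}. The answer is yes below a fibered knot, which in fact has only finitely many predecessors \cite{bhs26,agre26}. Recall that a knot is {\em thin} if its knot Floer homology is supported on a single diagonal, as is the case for alternating and quasi-alternating knots \cite{os03,mo08}. We answer Gordon's question below any such knot:

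\begin{cor}
\label{cor:chain}
If $K$ is thin and $J_n \leq \dots \leq J_1 \leq J_0 = K$ are distinct knots, then $n \leq g(K) - g_4(K)$.
\end{cor}

\begin{proof}
Zemke proved that $\HFK(J_i)$ injects into $\HFK(K)$ preserving the bigrading \cite{zem19}. Hence each $J_i$ is thin, and so coherent. By Theorem \ref{thm:main}, $g(K) - n \geq g(J_n) \geq g_4(J_n) = g_4(K)$.
\end{proof}

Connected sums of copies of the ribbon knot $6_1$ attain this bound for every $n$.

The model for our proof is a criterion of Gordon: a ribbon concordance which preserves the degree of the Alexander polynomial joins isotopic knots, provided the commutator subgroup of $\pi_1(S^3 - K_1)$ is transfinitely nilpotent \cite[Lemma 3.4]{gor81}. Mayland and Murasugi verified the proviso for pseudo-alternating knots whose leading coefficient is a prime power \cite{mm76}, and this is the source of the hypothesis in Boninger's theorem. We do not verify it in general. Instead we move one step down the derived series, where more is true:

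\begin{thm}
\label{thm:free}
If $K$ is coherent, then the second commutator subgroup of $\pi_1(S^3 - K)$ is free. In particular, the groups of alternating knots and of positive knots are residually solvable.
\end{thm}

The price is that we must control the homology of a metabelian cover of the concordance exterior, and this takes up most of the paper.

We leave open whether alternating knots are transfinitely nilpotent \cite[Question 5.2]{gor81}, and whether their predecessors are alternating \cite[Conjecture 9]{grow23}. We also do not know how to treat knots which are not coherent. A positive answer to the following would extend Theorem \ref{thm:main} and settle Gordon's question on descending sequences.

\begin{question}
Suppose that $K_0 \leq K_1$ have the same genus $g$, and that $\HFK(K_0,g) \cong \HFK(K_1,g)$. Is $K_0 \simeq K_1$?
\end{question}

\subsection*{Outline}

In Section \ref{sec:two}, we deduce Theorem \ref{thm:main} from Theorem \ref{thm:free} and a homological statement, Proposition \ref{prop:meta}. These are proved in Sections \ref{sec:three} and \ref{sec:four}, respectively.

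\section{Proof of the Main Theorem}
\label{sec:two}

Let $C$ be a ribbon concordance from $K_1$ to $K_0$. Write $X_0$, $X_1$, and $W$ for the exteriors of $K_0$, $K_1$, and $C$, and write $G_0$, $G_1$, and $G_W$ for their fundamental groups. A tilde denotes the infinite cyclic cover, $t$ generates its deck group, and $G'$ and $G''$ are the first two derived subgroups of a group $G$.

Gordon showed that $W$ is obtained from $X_0 \times I$ by attaching equally many $1$- and $2$-handles, that $H_*(W,X_0) = 0$, that $G_0 \to G_W$ is injective, and that $G_1 \to G_W$ is surjective \cite[Section 3]{gor81}. The next reduction is also his.

\begin{lemma}
\label{lem:gordon}
If $G_1 \to G_W$ is injective, then $K_0 \simeq K_1$.
\end{lemma}

\begin{proof}
We obtain an injection $G_0 \to G_W \cong G_1$ preserving meridian and longitude. Since $X_1$ is aspherical, it is induced by a map $X_0 \to X_1$ which restricts to a homeomorphism of boundaries. This map has degree one, so $G_0 \to G_1$ is also onto. Waldhausen's theorem \cite{wal68} now gives $K_0 \simeq K_1$.
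\end{proof}

We will use Reidemeister torsion in the following form \cite{tur01}. Let $A$ be a torsion-free abelian group, written additively. We write elements of the domain $\Z[A]$ as $f = \sum_x f_x z^x$, and we set $\bar f = \sum_x f_x z^{-x}$ and $\epsilon(f) = \sum_x f_x$. The symbol $\doteq$ means equality up to a unit $\pm z^x$. A compact pair $(Y,F)$ with a homomorphism $H_1(Y) \to A$ has a torsion $\tau(Y,F)$ in the fraction field of $\Z[A]$. It is defined up to units, and it is zero unless the pair is acyclic over that field. If $Y$ is built on $F$ from equally many $1$- and $2$-handles, then $\tau(Y,F)$ is the determinant of the boundary map $C_2(Y,F;\Z[A]) \to C_1(Y,F;\Z[A])$. In particular, it lies in $\Z[A]$.

\begin{lemma}
\label{lem:torsion}
Let $N$ be a compact oriented $3$-manifold and $F \subset \partial N$ a subsurface. Form $Z$ by attaching equally many $1$- and $2$-handles to $N \times I$ along the interior of $N \times \{1\}$, and let $N'$ be the new top boundary. Fix a homomorphism $H_1(Z) \to A$. If $\tau(N,F)$ and $\beta = \tau(Z,N)$ are non-zero, then
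$$
\tau(N',F) \doteq \tau(N,F) \, \beta \bar\beta.
$$
\end{lemma}

\begin{proof}
Turned upside down, $Z$ is built on $N'$ from $2$- and $3$-handles, and the boundary map is, up to sign, the conjugate transpose of the original one. Hence $\tau(Z,N') \doteq \bar\beta^{-1}$. Multiplicativity of torsion gives $\tau(N,F) \beta \doteq \tau(Z,F) \doteq \tau(N',F) \bar\beta^{-1}$.
\end{proof}

The following lemma is essentially \cite[Proposition 4.5]{bon25}.

\begin{lemma}
\label{lem:alex}
Suppose that $K_1$ is coherent and $g(K_0) = g(K_1)$. Then $K_0$ is coherent, $\Delta_{K_0} = \Delta_{K_1}$, and $H_*(\wt W, \wt X_j) = 0$ for $j = 0,1$.
\end{lemma}

\begin{proof}
Let $g$ be the common genus. The group $\HFK(K_0,g)$ is non-zero \cite{os04}, and it injects into $\HFK(K_1,g)$ preserving the Maslov grading \cite{zem19}. Thus $K_0$ is coherent, and both Alexander polynomials have span $2g$. Let $f \in \Z[t^{\pm 1}]$ be the determinant of $C_2(\wt W,\wt X_0) \to C_1(\wt W,\wt X_0)$, so that $f(1) = \pm 1$. Lemma \ref{lem:torsion}, with $F$ a meridional annulus, gives $\Delta_{K_1} \doteq \Delta_{K_0} f \bar f$ (cf.~\cite{gil84}). Comparing spans shows that $f$ is a unit. Hence the boundary map and its conjugate transpose are both invertible.
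\end{proof}

The same holds one level deeper, as we will show in Section \ref{sec:four}:

\begin{prop}
\label{prop:meta}
Suppose that $K_1$ is coherent and $g(K_0) = g(K_1) \geq 1$. Then $H_1(G_1'') \to H_1(G_W'')$ is an isomorphism, and $H_2(G_W'') = 0$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Zemke proved that $g(K_0) \leq g(K_1)$ \cite{zem19}. Suppose that equality holds. If the genus is zero, then both knots are trivial, so assume it is not.

By Lemma \ref{lem:alex}, the map $G_1 \to G_W$ induces isomorphisms $G_1/G_1' \cong G_W/G_W'$ and $G_1'/G_1'' \cong G_W'/G_W''$. Its kernel therefore lies in $G_1''$. Stallings proved that a homomorphism which is bijective on $H_1$ and surjective on $H_2$ induces isomorphisms on all lower central quotients \cite{sta65}. By Proposition \ref{prop:meta}, this applies to $G_1'' \to G_W''$, so the kernel lies in every term of the lower central series of $G_1''$. This group is free by Theorem \ref{thm:free}, and free groups are residually nilpotent. Thus the kernel is trivial, and Lemma \ref{lem:gordon} completes the proof.
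\end{proof}

\begin{rmk}
Coherence cannot be weakened to the condition that $\Delta_{K_1}$ has span $2g(K_1)$, even if $K_1$ has a definite Seifert form. Express the trefoil as a twisted double of the unknot, and let $K_1$ be the same twisted double of a non-trivial ribbon knot. Then $K_1$ is a satellite knot of genus one, it has the Seifert form of the trefoil, and it is ribbon concordant to the trefoil. Nor does Theorem \ref{thm:positive} extend to strongly quasipositive knots, since some of these are not band prime \cite[Section 4.1]{bamo17}.
\end{rmk}

\section{The Second Commutator Subgroup}
\label{sec:three}

Throughout this section $K$ is a non-trivial coherent knot with exterior $X$ and group $G$, and $a \geq 1$ is the absolute value of the leading coefficient of $\Delta_K$. Let $S$ be a minimal genus Seifert surface. Cutting $X$ along $S$ yields a taut sutured manifold $M$ with $H_2(M) = 0$, whose boundary contains two copies $S_\pm$ of $S$. It is built on either copy from equally many $1$- and $2$-handles. The maps $H_1(S_\pm) \to H_1(M)$ are given by a Seifert matrix and its transpose, so $H_2(M,S_\pm) = 0$ and $|H_1(M,S_\pm)| = a$.

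We use sutured Floer homology with $\mathbb{F}_2$ coefficients, for which the results of Juh\'asz quoted below hold with the same proofs. We identify relative Spin$^c$ structures affinely with $H_1(M)$. The first lemma is an observation of Friedl, Juh\'asz, and Rasmussen \cite[Corollary 6]{fjr11}.

\begin{lemma}
\label{lem:digits}
There is a set $D \subset H_1(M)$ of $a$ elements such that:
\begin{enumerate}
\item $SFH(M,\mathfrak{s})$ has dimension one for $\mathfrak{s} \in D$ and vanishes otherwise;
\item $\tau(M,S_-) \doteq \sum_{d \in D} z^d$ and $\tau(M,S_+) \doteq \sum_{d \in D} z^{-d}$ in $\Z[H_1(M)]$; and
\item $D$ is a set of coset representatives both for $H_1(S_-)$ and for $H_1(S_+)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Juh\'asz proved that $SFH(M) \cong \HFK(K,g(K))$ \cite[Theorem 1.5]{juh08}, and this has dimension $a$ by coherence. The coefficients of $\tau(M,S_-)$ are the Euler characteristics of the groups $SFH(M,\mathfrak{s})$, and the image of $\tau(M,S_-)$ in $\Z[H_1(M,S_-)]$ is, up to sign, the sum of all the group elements \cite[Theorem 1 and Proposition 5]{fjr11}. Thus each of the $a$ cosets of $H_1(S_-)$ supports Floer homology, and there is room for only one generator in each. This proves the statements about $S_-$. Turning the handle decomposition over gives $\tau(M,S_+) \doteq \overline{\tau(M,S_-)}$, and \cite[Proposition 5]{fjr11} applied with the sutures reversed gives the rest.
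\end{proof}

We call the elements of $D$ {\em digits}. Write $\wt X = \bigcup_{i \in \Z} M^i$, where $M^i = t^i M^0$ is a copy of $M$ whose surfaces $S_-$ and $S_+$ are the lifts $S^i$ and $S^{i+1}$ of $S$. Let $A = H_1(\wt X)$. Classically, $A$ is a torsion-free abelian group of finite rank, and $t - 1$ is an automorphism of it \cite{crow63}. Let $A^{\geq i}$ and $A^{<i}$ be the images in $A$ of the first homology groups of $\wt X^{\geq i} = \bigcup_{l \geq i} M^l$ and $\wt X^{<i} = \bigcup_{l < i} M^l$.

\begin{lemma}
\label{lem:distinct}
The map $H_1(M^0) \to A$ is injective. Regarding $D$ as a subset of $A$ by this map, distinct digits are distinct modulo $A^{\geq 1}$ and distinct modulo $A^{<0}$.
\end{lemma}

\begin{proof}
Since $H_2(M,S_\pm) = 0$, the group $H_1(M^0)$ injects into the first homology of any connected union of the $M^i$ containing $M^0$. Suppose that $x \in H_1(M^0)$ maps into $A^{\geq 1}$. By the Mayer--Vietoris sequence for $\wt X = \wt X^{<1} \cup \wt X^{\geq 1}$, the image of $x$ in $H_1(\wt X^{<1})$ comes from $H_1(S^1)$. Hence $x \in H_1(S^1)$. Likewise, if $x$ maps into $A^{<0}$, then $x \in H_1(S^0)$. Now apply Lemma \ref{lem:digits}(3).
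\end{proof}

The next lemma uses a rank one vertex of the sutured Floer polytope, as in Altman's work on depth one foliations \cite{alt14}. The last step of its proof is a device used by Fisher to bound the cohomological dimension of kernels \cite{fis24}.

\begin{lemma}
\label{lem:h2}
Let $\wh M$ be the universal abelian cover of $M$, and let $\wh S_\pm$ be the preimage of $S_\pm$. Then $H^2(\wh M,\wh S_\pm;\cE) = 0$ for every local coefficient system $\cE$ on $\wh M$.
\end{lemma}

\begin{proof}
We treat $S_-$, the other case being symmetric. Choose a primitive class $\phi \in H^1(M;\Z)$ which is injective on $D$. Let $Y \to M$ be the associated infinite cyclic cover, and let $F \subset Y$ be the preimage of $S_-$. Since $\wh M$ covers $Y$, Shapiro's lemma reduces us to showing that $H^2(Y,F;\cE) = 0$ for every local system $\cE$ on $Y$.

Juh\'asz proved that if $M$ is taut and balanced and $H_2(M) = 0$, then every class in $H_2(M,\partial M)$ is represented by a surface $\Sigma$ giving a taut decomposition $M \leadsto M'$, such that $SFH(M')$ is the summand of $SFH(M)$ on which pairing with the class is minimal \cite[Corollary 4.15]{juh10}. Apply this to the dual of $\phi$. By Lemma \ref{lem:digits}(1), $SFH(M')$ has dimension one, so $M'$ is a product sutured manifold \cite[Theorem 9.7]{juh08}. Up to collars, the bottom surface of this product is $(S_- \cap M') \cup \Sigma_-$, where $\Sigma_-$ is one of the two copies of $\Sigma$ in $\partial M'$.

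Write $Y$ as a union of copies $M'_j$ of $M'$, indexed so that $M'_{j+1}$ meets $M'_j$ along $\Sigma_- \subset M'_{j+1}$, and let $Y_j = \bigcup_{l \leq j} M'_l$. Then $F \cup Y_{j+1}$ arises from $F \cup Y_j$ by attaching a product along its bottom surface. It follows that $H^*(Y, F \cup Y_j;\cE) = 0$ for all $j$. Letting $j \to -\infty$, we see that the cochains on $(Y,F)$ which vanish near one particular end of $Y$ form an acyclic complex. Repeating the argument with $-\phi$ gives the same conclusion for the other end.

Now $H^*(Y,F;\cE) = H^*(M,S_-;\cE')$, where $\cE' = \prod_{j \in \Z} \cE$ is the coinduced system. Let $\cE_\pm \subset \cE'$ consist of the sequences which vanish for $\pm j \gg 0$. We have just shown that $H^*(M,S_-;\cE_\pm) = 0$. The sum map $\cE_+ \oplus \cE_- \to \cE'$ is onto, and $H^2(M,S_-;\,\cdot\,)$ is right exact because $(M,S_-)$ has no $3$-handles. Hence $H^2(M,S_-;\cE') = 0$.
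\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
The theorem is trivial for the unknot. Otherwise, let $\wh X$ be the universal abelian cover of $\wt X$, an aspherical manifold with fundamental group $G''$, and let $\cE$ be any local system on it. Let $V_0 \subset \wh X$ be the preimage of $S^0$, and for $n \geq 1$ let $V_n$ be the preimage of $\bigcup_{-n \leq i < n} M^i$. By Lemma \ref{lem:distinct}, each component of the preimage of $M^i$ is a copy of $\wh M$. Thus $H^2(V_{n+1},V_n;\cE) = 0$ for all $n \geq 0$, by excision and Lemma \ref{lem:h2}.

Consider a cellular $2$-cocycle on $\wh X$ with coefficients in $\cE$. It has a primitive on $V_0$, since $V_0$ is homotopy equivalent to a graph. The obstruction to extending a primitive from $V_n$ to $V_{n+1}$ lies in $H^2(V_{n+1},V_n;\cE)$, so by induction it has a primitive on all of $\wh X$. Therefore $G''$ has cohomological dimension at most one, and it is free by the Stallings--Swan theorem \cite{sta68,swa69}. Since the derived series of a free group has trivial intersection, $G$ is residually solvable.
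\end{proof}

\section{The Metabelian Cover}
\label{sec:four}

In this section we prove Proposition \ref{prop:meta}, and we assume its hypotheses throughout. By Lemma \ref{lem:alex}, both knots are coherent with the same value of $a$, and we may identify
$$
A = H_1(\wt X_0) = H_1(\wt W) = H_1(\wt X_1).
$$
We use the notation of Section \ref{sec:three} for $K_j$, adding a subscript $j$. Let $R = \Z[A]$, on which $t$ acts by the ring automorphism $z^x \mapsto z^{tx}$. In an expression such as $t^n f \cdot h$, the automorphism applies only to $f$. Set
$$
\tau_j = \sum_{d \in D_j} z^d, \qquad T_j^{m,n} = \prod_{m \leq i < n} t^i \tau_j.
$$

Choose a lift to $\wt W$ of each handle of $W$, and say that its image under $t^i$ has {\em level} $i$. Lift these handles to the universal abelian cover of $\wt W$, equivariantly with respect to a lift of $t$. The boundary map $C_2(\wt W,\wt X_0;R) \to C_1(\wt W,\wt X_0;R)$ then has an infinite matrix $B$, with rows indexed by $2$-handles and columns by $1$-handles. Each row and column has finitely many non-zero entries, and translating both a row and a column by $t$ applies $t$ to their common entry.

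Our goal is to show that the conjugate transpose of $B$ is surjective. The idea is easiest to see if we pretend that $\tau_1 = \tau_0 \beta \bar\beta$ for some $\beta \in R$ with $\epsilon(\beta) = \pm 1$. Give $R$ the inner product in which the $z^x$ are orthonormal, so that $\langle fh, f' \rangle = \langle f, \bar h f' \rangle$. Since coefficients are integers,
\begin{equation}
\label{eq:integral}
\|f\|^2 \geq |\epsilon(f)| \quad \text{for all } f \in R.
\end{equation}
We would get $|D_0 \cap D_1| = \langle \tau_1,\tau_0 \rangle = \|\tau_0\beta\|^2 \geq a$, so $\tau_0 = \tau_1$ and $\beta$ would be a unit. In reality we have such an identity only for long stretches of the cyclic cover, and only with error terms at the two ends.

\begin{lemma}
\label{lem:truncate}
There exist $\delta \geq 0$ and elements $P,P',Q,Q' \in R$ of non-zero augmentation with the following property. For every sufficiently large $n$, there is a finite square submatrix of $B$ which uses all columns with level in $[\delta,n-\delta)$, and whose determinant $\beta_n$ satisfies $\epsilon(\beta_n) \neq 0$ and
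\begin{equation}
\label{eq:chain}
P \cdot T_1^{0,n} \cdot t^n P' = \pm\, Q \cdot T_0^{0,n} \cdot t^n Q' \cdot \beta_n \bar\beta_n.
\end{equation}
\end{lemma}

\begin{proof}
We first choose the submatrix. Let $C_i = C_i(\wt W,\wt X_0;\Q)$. By Lemma \ref{lem:alex}, $\partial : C_2 \to C_1$ is an isomorphism of finitely generated free $\Q[t^{\pm 1}]$-modules. Hence there is $\delta$ such that $\partial^{-1}$ changes levels by at most $\delta$. Split $C_2 = C_2^{<0} \oplus C_2^{\geq 0}$ by level, and for a $1$-handle $e$ write $\partial^{-1} e = e^- + e^+$ accordingly. The vectors $e^-$ span $C_2^{<0}$. They vanish when $e$ has level at least $\delta$, and those for which $e$ has level less than $-\delta$ are independent. So there is a set $\cN^-$ of $1$-handles, containing all of level $< -\delta$ and none of level $\geq \delta$, whose vectors $e^-$ form a basis of $C_2^{<0}$. Similarly there is a set $\cN^+$, containing all $1$-handles of level $\geq \delta$ and none of level $< -\delta$, whose vectors $e^+$ form a basis of $C_2^{\geq 0}$.

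For $n \geq 2\delta$, the set $\partial^{-1}(\cN^- \cup t^n \cN^+)$ projects to a basis of $C_2^{<0} \oplus C_2^{\geq n}$. Let us {\em retain} the $2$-handles with level in $[0,n)$ and the $1$-handles outside $\cN^- \cup t^n\cN^+$, and {\em omit} the others. Then the retained handles determine a square submatrix of $B$ with $\epsilon(\beta_n) \neq 0$. All retained handles have level in $[-\delta,n+\delta)$, and no omitted handle has level in $[\delta,n-\delta)$.

Next we realize this submatrix by a cobordism. Each $1$-handle of $W$ contributes a generator of $G_W$, and sliding one of its feet around a loop multiplies that generator by an arbitrary element of $G_0$. By Lemma \ref{lem:alex}, $G_0$ surjects onto $G_W/G_W''$, so we may assume from the outset that all of these generators lie in $G_W''$. Draw the $1$-handles as dotted circles bounding disjoint disks. Together with the attaching circles of the $2$-handles they form a framed link $L \subset X_0$, and surgery on $L$ yields $X_1$.

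The map $\pi_1(X_0 - L) \to G_W/G_W''$ kills every meridian and every framing curve of $L$. Thus $L$ lifts to a periodic link $\wt L \subset \wt X_0$, and the map $H_1(\wt X_0 - \wt L) \to A$ extends over the surgery on any sublink and over the corresponding cobordism. The entries of $B$ are equivariant intersection numbers of attaching circles with disks, computed in the universal abelian cover of $\wt X_0$. They are therefore unchanged when other components are erased.

Let $\wt Y_n$ be the result of surgery on $\wt X_0$ along the retained sublink. It is also obtained from $\wt X_1$ by undoing the omitted surgeries. By compactness and periodicity, there is $k_1 \geq 0$, independent of $n$, such that the surgery solid tori of level $<\delta$ lie in the interior of $\wt X_1^{<k_1}$, and those of level $\geq n - \delta$ lie in the interior of $\wt X_1^{\geq n-k_1}$. So for large $n$, the manifold $\wt Y_n$ contains $\bigcup_{k_1 \leq i < n-k_1} M_1^i$. Now choose $k_0 \geq 0$, independent of $n$, so large that
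$$
N_n = \bigcup_{-k_0 \leq i < n+k_0} M_0^i
$$
contains the retained sublink and its disks in its interior, and so that $S_0^{-k_0}$ and $S_0^{n+k_0}$ lie strictly on either side of $\bigcup_{k_1 \leq i < n-k_1} M_1^i$ in $\wt Y_n$. Surgery on $N_n$ along the retained sublink then gives
$$
Y_n = Y^- \cup \bigcup_{k_1 \leq i < n-k_1} M_1^i \cup t^n Y^+.
$$
Here $Y^-$ and $Y^+$, with their homomorphisms to $A$, do not depend on $n$, because the pattern of omitted handles at each end does not.

Each $Y^\pm$ is a connected sutured manifold between Seifert surfaces of the same genus, so it is built on its left-hand surface from equally many $1$- and $2$-handles. Let $P, P' \in R$ be the resulting torsions of $Y^-$ and $Y^+$. The boundary map of $(Y_n,S_0^{-k_0})$ is block triangular, as is that of $(N_n,S_0^{-k_0})$. Hence Lemma \ref{lem:torsion} gives
$$
P \cdot T_1^{k_1,n-k_1} \cdot t^n P' \doteq T_0^{-k_0,n+k_0} \cdot \beta_n \bar\beta_n.
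$$
In particular, $\epsilon(P)$ and $\epsilon(P')$ are non-zero. Multiplying by $T_1^{0,k_1} T_1^{n-k_1,n}$ yields \eqref{eq:chain} with $Q = T_0^{-k_0,0}T_1^{0,k_1}$ and $Q' = T_0^{0,k_0}T_1^{-k_1,0}$, except for a factor $z^{x_n}$ on the right.

To remove this factor, define the barycenter $\mu(f) = \epsilon(f)^{-1} \sum_x f_x\, x \in A \otimes \Q$ whenever $\epsilon(f) \neq 0$. It converts products to sums, commutes with $t$, and vanishes on $\beta_n\bar\beta_n$. Since $\sum_{0 \leq i<n} t^i = (t^n - 1)(t-1)^{-1}$ on $A \otimes \Q$, taking barycenters shows that $x_n = y + t^n y'$ for some $y,y' \in A \otimes \Q$ independent of $n$. Then $t^n(t-1)y' = x_{n+1} - x_n$ lies in $A$. Hence $y'$ lies in $A$, and so does $y$. Replace $Q$ and $Q'$ by $z^y Q$ and $z^{y'} Q'$.
\end{proof}

We now apply \eqref{eq:integral} to \eqref{eq:chain}. The operator in the following proof records the carries in an addition of digit strings. It is a relative of the contact matrix from the theory of self-similar tilings \cite{grha94}.

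\begin{lemma}
\label{lem:ends}
There are non-zero $U,U' \in R$ such that $\beta_n\bar\beta_n$ divides $U \cdot t^n U'$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
For $k \geq 0$, put $A_+ = A_0^{\geq -k}$, $A_- = A_1^{<k}$, and $\Lambda = A_+ \cap A_-$. Then $tA_+ \subset A_+$ and $A_- \subset tA_-$. Both subgroups exhaust $A$ as $k$ grows, and each $H_1(M_j^0)$ is finitely generated. We may thus fix $k$ so that $A_1^{\geq 0} \subset A_+$, $A_0^{<0} \subset A_-$, and $P,P',Q,Q'$ are supported in $\Lambda$. Then $E = T_0^{-k,0} T_1^{0,k}$ is also supported in $\Lambda$.

The shifted digit sets $D_0' = t^{-k}D_0$ and $D_1' = t^k D_1$ lie in $A_+ \cap tA_-$. By Lemma \ref{lem:distinct}, the elements of $D_0'$ are distinct modulo $tA_+$, and those of $D_1'$ are distinct modulo $A_-$. Let $\sigma_j = \sum_{d \in D_j'} z^d$ and $\Pi_j^n = \prod_{0 \leq i < n} t^i\sigma_j$. Multiplying \eqref{eq:chain} by $T_0^{-k,0}T_1^{n,n+k}$ gives
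\begin{equation}
\label{eq:shifted}
PE \cdot \Pi_1^n \cdot t^n P' = \pm f_n \, \beta_n\bar\beta_n, \quad \text{where } f_n = Q \cdot \Pi_0^n \cdot t^n(EQ').
\end{equation}
Take the inner product of both sides with $f_n$. Setting $u = P\,\overline{Q}\,E$ and $w = \overline{P'}\,Q'E$, which are supported in $\Lambda$, we obtain from \eqref{eq:integral} that
\begin{equation}
\label{eq:lower}
\big| \langle u \cdot \Pi_1^n, \ \Pi_0^n \cdot t^n w \rangle \big| = \|f_n\beta_n\|^2 \geq a^n.
\end{equation}

Define maps $I_0,I_1 : \ell^2(\Lambda) \to \ell^2(A)$ of real Hilbert spaces by
$$
I_0 h = a^{-1/2} \sigma_0 \cdot th, \qquad I_1 h = a^{-1/2}\sigma_1 \cdot h.
$$
The $a$ translates of $t\Lambda$ by $D_0'$ are disjoint, as are the $a$ translates of $\Lambda$ by $D_1'$. Hence $I_0$ and $I_1$ are isometric embeddings, and $\Phi = I_0^* I_1$ has norm at most one. For $c,c' \in \Lambda$, the number $a \langle \Phi z^c, z^{c'} \rangle$ counts the pairs $(d,d') \in D_1' \times D_0'$ with $c + d = d' + tc'$. We claim that
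\begin{equation}
\label{eq:power}
\langle z^c \cdot \Pi_1^n, \ \Pi_0^n \cdot t^n z^{c'} \rangle = a^n \langle \Phi^n z^c, z^{c'} \rangle.
\end{equation}
The left side counts the solutions of
$$
c + \sum_{0 \leq i<n} t^i d_i = \sum_{0 \leq i<n} t^i d_i' + t^n c', \qquad d_i \in D_1', \quad d_i' \in D_0'.
$$
A solution determines carries $c = c_0, c_1, \dots, c_n = c'$ in $A$ by the rule $c_i + d_i = d_i' + tc_{i+1}$. Induction from the left shows that each $c_i$ lies in $A_-$, and induction from the right shows that each lies in $A_+$. So all carries lie in $\Lambda$, and these sequences are exactly what the right side of \eqref{eq:power} counts.

Let $|u|$ and $|w|$ be obtained by taking absolute values of coefficients. Since $\Phi$ has non-negative entries, \eqref{eq:lower} and \eqref{eq:power} give $\langle \Phi^n |u|, |w| \rangle \geq 1$ for all large $n$. By the mean ergodic theorem for contractions of Hilbert space, the averages of the vectors $\Phi^n|u|$ converge to a fixed vector $h$ of $\Phi$. It is non-zero, because $\langle h,|w| \rangle \geq 1$. Then $\langle I_1 h, I_0 h \rangle = \|h\|^2$, so equality in the Cauchy--Schwarz inequality gives $\sigma_1 \cdot h = \sigma_0 \cdot th$.

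Each side of this equation is a sum of translates with disjoint supports. The equation therefore still holds if we replace $h$ by the indicator function $H$ of the set on which $h$ takes a given non-zero value. This set is finite, so $H$ is a non-zero element of $R$ with $\sigma_1 \cdot H = \sigma_0 \cdot tH$. By induction, $\Pi_1^n \cdot H = \Pi_0^n \cdot t^n H$. Multiplying \eqref{eq:shifted} by $H$ and cancelling $\Pi_0^n$ leaves
$$
PE \cdot t^n(P'H) = \pm\, QH \cdot t^n(EQ') \cdot \beta_n\bar\beta_n.
$$
Take $U = PE$ and $U' = P'H$.
\end{proof}

A factor of $\beta_n$ arising from the middle of the matrix must therefore divide a product of terms arising from its two ends. The digit condition rules this out.

\begin{lemma}
\label{lem:unit}
Let $U,U' \in R$ be non-zero. Suppose that $p \in R$ divides $t^m\tau_1$ or $t^m\bar\tau_1$ for some $m$, and that it divides $t^{-i}U \cdot t^i U'$ for all sufficiently large $i$. Then $p$ is a unit.
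\end{lemma}

\begin{proof}
Suppose not. The non-zero coefficients of $\tau_1$ equal one, so $p$ has at least two terms. Choose an edge of its Newton polytope in $A \otimes \R$, and let $\ell$ be the parallel line through the origin. Since $A$ is countable, there is a linear functional $\psi$ whose maximum on the polytope is attained exactly on this edge and which satisfies $A \cap \ker\psi = A \cap \ell$. For non-zero $f \in R$, let $\init(f)$ be the sum of the terms of $f$ on which $\psi$ is maximal, translated so as to lie in $\Z[A \cap \ell]$. Up to units, this operation is multiplicative. The element $q = \init(p)$ has at least two terms, and hence so does $\init(f)$ whenever $p$ divides $f$.

Applying this to the first hypothesis, we find that $t^{-m}\ell$ is spanned by a difference $x$ of two elements of $D_1$. Applying it to the second, we find that for each large $i$, one of $t^i\ell$ and $t^{-i}\ell$ is spanned by a difference of two points in the support of $U$ or of $U'$. There are only finitely many such lines, so $t^r\ell = \ell$ for some $r \geq 1$. Doubling $r$ if necessary, $t^r$ acts on $\ell$, and hence on $x$, as multiplication by a positive fraction $u/v$ in lowest terms. If $u = 1$, then $x = v\,t^r x \in A_1^{\geq 1}$. If $v = 1$, then $x = u\,t^{-r}x \in A_1^{<0}$. Both contradict Lemma \ref{lem:distinct}, so $u,v \geq 2$.

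Only finitely many cosets of $\ell$ meet the supports of $U$ and $U'$. Translate the part of $U$ or $U'$ lying on each such coset into $\Z[A \cap \ell]$. For a suitable rational generator of $\ell$, these parts and $q$ become, up to units, polynomials in one variable $y$ of degree at most some constant $\kappa$. For $i = rs$, the automorphism $t^i$ preserves $\ell$, so
$$
\init(t^{-i}U) \doteq U_s\big(y^{(v/u)^s}\big), \qquad \init(t^iU') \doteq U_s'\big(y^{(u/v)^s}\big),
$$
where $U_s$ and $U_s'$ are among these non-zero polynomials. Substitute $y^{(uv)^s}$ for $y$. For large $s$, we find that
$$
q\big(y^{(uv)^s}\big) \quad \text{divides} \quad U_s\big(y^{v^{2s}}\big) \, U_s'\big(y^{u^{2s}}\big).
$$
This holds in $\C[y^{\pm 1}]$, because the ring of Laurent polynomials with rational exponents is free over $\C[y^{\pm 1}]$ on a basis containing $1$.

Fix a non-zero complex root $\zeta$ of $q$. All $(uv)^s$ solutions of $y^{(uv)^s} = \zeta$ are roots of the product on the right. On this set of solutions, $y \mapsto y^{v^{2s}}$ is $v^s$-to-one and $y \mapsto y^{u^{2s}}$ is $u^s$-to-one. Therefore $(uv)^s \leq \kappa (v^s + u^s)$ for all large $s$. This is impossible, as $u,v \geq 2$.
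\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:meta}]
Homology of $\wt X_1$ and $\wt W$ with coefficients in $R$ is the homology of their universal abelian covers, whose fundamental groups are $G_1''$ and $G_W''$.

Since $X_0$ is homotopy equivalent to a $2$-complex, so is $W$. The surface $S_1^0$ is homotopy equivalent to a graph, so $(\wt W,S_1^0)$ is homotopy equivalent to a CW pair of dimension two. We have $H_2(\wt W,S_1^0;\Q) = 0$, by Lemma \ref{lem:alex} and the fact that $H_*(M_1,S_\pm;\Q) = 0$. The boundaries of any finite set of $2$-cells thus have a maximal minor with non-zero augmentation, so they are independent over $R$. Hence
$$
H_2(\wt W,S_1^0;R) = 0.
$$
It follows that $H_2(\wt W;R) = 0$, and so $H_2(G_W'') = 0$ by Hopf's theorem.

The complex $C_*(\wt W,\wt X_1;R)$ has the form $\partial^* : C_3 \to C_2$, where $\partial^*$ is given up to sign by the conjugate transpose of $B$. In particular, the basis of $C_3$ corresponds to the columns of $B$. It remains to show that $\partial^*$ is onto, for then $H_1(\wt X_1;R) \to H_1(\wt W;R)$ is an isomorphism.

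Let $R'$ be obtained from $R$ by inverting all $t^m\tau_1$ and $t^m\bar\tau_1$. By Lemma \ref{lem:digits}(2), $H_*(\wt X_1,S_1^0;R') = 0$. Localization is exact, so the sequence of the triple $(\wt W,\wt X_1,S_1^0)$ gives $H_2(\wt W,\wt X_1;R') = 0$. Suppose toward a contradiction that $\eta \in C_2$ is not in the image of $\partial^*$. Then $\Theta \eta = \partial^* \xi$ for some $\xi \in C_3$ and some product $\Theta$ of the inverted elements, and $\xi$ is not divisible by $\Theta$.

Let $\mathcal{S}$ be the finite set of basis elements appearing in $\xi$. Choose a finitely generated subgroup of $A$ whose group ring $R_0$ contains the factors of $\Theta$ and the coordinates of $\xi$, of $\eta$, and of $\partial^* e$ for each $e \in \mathcal{S}$. As $R_0$ is a unique factorization domain, some prime $p \in R_0$ divides $\Theta$ to a higher power than it divides $\xi$. Dividing $\xi$ by the largest possible power of $p$ produces a non-trivial linear relation over the domain $R_0/(p)$ among the vectors $\partial^* e$, $e \in \mathcal{S}$. Hence $p$ divides every $|\mathcal{S}| \times |\mathcal{S}|$ minor formed from these vectors.

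For large $i$, every element of $t^i\mathcal{S}$ has level in $[\delta,2i-\delta)$. Laplace expansion along the corresponding columns shows that $t^ip$ divides $\bar\beta_{2i}$. By Lemma \ref{lem:ends}, $p$ divides $t^{-i}U \cdot t^iU'$. It also divides one of the factors $t^m\tau_1$ or $t^m\bar\tau_1$ of $\Theta$. Lemma \ref{lem:unit} now implies that $p$ has the form $\pm z^x$, which contradicts the choice of $p$ as a prime of $R_0$.
\end{proof}

\end{document}
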